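\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=.9in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\lam}{\lambda}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fR}{\mathfrak R}
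\newcommand{\sd}{\mathsf d}
\newcommand{\jump}[1]{[\![#1]\!]}

\begin{document}

\title[Triple junctions]{Well-posedness and stability of the triple junction problem in 2-D and 3-D Navier--Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study three or more immiscible viscous fluids whose interfaces carry surface tension and meet at moving triple points or triple lines. The fluids obey the incompressible Navier--Stokes equations, and the tensions balance at the junctions according to Neumann's law. We prove local well-posedness in two and three dimensions, for smooth data of any size and for arbitrary densities, viscosities and junction angles. We also prove that equilibria with positive second variation are exponentially stable up to rigid motions, and that every standard double bubble, with equal or unequal tensions, is such an equilibrium. The main tools are uniform resolvent estimates, an analytic interpolation argument that replaces corner asymptotics, and a contraction in time-weighted H\"older spaces.
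\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem in Eulerian coordinates}

Let $\Om\subset\R^d$, $d\in\{2,3\}$, be a bounded smooth domain filled with immiscible fluids. Their interfaces form a \emph{cluster} $\Ga=\bigcup_i\Ga_i\subset\Om$. By this we mean finitely many compact, connected, embedded hypersurfaces $\Ga_i$, called sheets, which have unit normals $n_i$ and meet only along their boundaries. Each component of $S=\bigcup_i\pa\Ga_i$ is a boundary component of exactly three sheets, whose outward unit conormals $\nu_i$ are pairwise non-parallel. Thus $S$ consists of points if $d=2$ and of closed curves if $d=3$. The components $\Om_j$ of $\Om\setminus\Ga$ are the phases, and we assume that each sheet separates two different phases. The $\Om_j$ are then Lipschitz domains.

The density $\rho$ and the viscosity $\mu$ are positive constants in each phase, and the tension $\sigma$ is a positive constant $\sigma_i$ on each sheet. The velocity $U$, the pressure $P$ and the moving cluster $\Ga(t)$ satisfy
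\begin{equation}\label{euler}
\left\{\begin{aligned}
&\rho(\pa_tU+U\cdot\nabla U)=\dive(\mu\mathbb DU-PI),\quad \dive U=0 &&\text{in }\Om\setminus\Ga(t),\\
&\jump U=0,\quad \jump{PI-\mu\mathbb DU}n_i=\sigma_iH_in_i &&\text{on }\Ga_i(t),\\
&\mathcal V_i=U\cdot n_i &&\text{on }\Ga_i(t),\\
&\textstyle\sum_i\sigma_i\nu_i=0 &&\text{on }S(t),\\
&U=0 &&\text{on }\pa\Om .
\end{aligned}\right.
\end{equation}
Here $\mathbb DU=\nabla U+\nabla U^\top$, $H_i=-\dive_{\Ga}n_i$, and $\mathcal V_i$ is the normal velocity. The jump is the value on the side to which $n_i$ points minus the value on the other side. Sums on $S$ run over the three sheets that meet there.

The fourth line is \emph{Neumann's law}. It can hold exactly when the three tensions satisfy the strict triangle inequalities, and it fixes the three angles. These can be any numbers in $(0,\pi)$ with sum $2\pi$.

Stresses may be singular at $S$, so we read the momentum equation and the stress balance in the variational sense:
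\begin{equation}\label{weak}
\int_0^T\!\!\int_\Om\rho U\cdot(\pa_t\varphi+U\cdot\nabla\varphi)-\mu\mathbb DU:\nabla\varphi=\int_0^T\sum_i\sigma_i\int_{\Ga_i(t)}\dive_\Ga\varphi
\end{equation}
for all solenoidal $\varphi\in C_c^\infty((0,T)\times\Om)$. Our solutions have continuous velocity and sheets that are $C^1$ up to $S$. The last three lines of \eqref{euler} hold pointwise.

\subsection{Equilibrium states}

For a vector field $v$ write $Nv=(v\cdot n_i|_{\Ga_i})_i$. A family $h=(h_i)$ of functions on the sheets is \emph{admissible} if on $S$ we have $h_i=z_h\cdot n_i$ for a vector $z_h$ normal to $S$. This vector is unique. The flux of $h$ out of $\Om_j$ is $q_j(h)=\sum\pm\int_{\Ga_i}h_i$, where the sum runs over the sheets bounding $\Om_j$ and the sign is positive when $n_i$ points outward. We write $q=(q_j)$.

An \emph{equilibrium} is a smooth cluster that obeys Neumann's law and $\sigma_iH_i=\jump P$ for constant pressures $P_j$. It is a critical point of $\sum\sigma_i|\Ga_i|-\sum P_j|\Om_j|$. The second variation of this functional is the symmetric form
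\begin{equation}\label{Q}
\cQ(h,\phi)=\sum_i\sigma_i\Big(\int_{\Ga_i}\big(\nabla_\Ga h_i\cdot\nabla_\Ga\phi_i-|\nabla_\Ga n_i|^2h_i\phi_i\big)-\int_{\pa\Ga_i}(z_h\cdot\pa_{\nu_i}n_i)\phi_i\Big)
\end{equation}
on admissible normal velocities; compare \cite{HMRR} and Section \ref{sec:stab}. Let $\cR$ be the space of all $N\zeta$, where $\zeta$ is an infinitesimal rigid motion. We call the equilibrium \emph{strictly stable} if $\cQ(h,h)>0$ for every admissible $h\in H^1(\Ga)\setminus\cR$ with $q(h)=0$.

A \emph{standard double bubble} consists of three spherical caps (circular arcs if $d=2$), one of them possibly flat, which have a common boundary and obey Neumann's law. It models a compound drop made of two liquids suspended in a third.

\subsection{Geometric reformulation}

Fix a smooth cluster $\Ga$ obeying Neumann's law, not necessarily an equilibrium. Fix also a solenoidal field $\bar u\in C^\infty(\bar\Om)$ that vanishes on $\pa\Om$, and let $\Psi_t$ be its flow. Lemma \ref{lem:E} provides a linear operator $E$ from admissible functions to compactly supported vector fields, with $NEh=h$. Set
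\begin{equation}\label{Phi}
\begin{gathered}
\Phi=\Psi_t\circ(\id+Eh),\quad F=\nabla\Phi,\quad F_h=I+\nabla Eh,\quad J=\det F=\det F_h,\quad M=J^{-1}F,\\
\Ga(t)=\Phi(\Ga),\qquad \tilde U:=U\circ\Phi=\bar u\circ\Phi+Mu .
\end{gathered}
\end{equation}
The matrix $M$ is the Piola transform, so $\dive U=0$ if and only if $\dive u=0$. The new unknown is $w=(u,h)$, with $u$ solenoidal and zero on $\pa\Om$. In these variables \eqref{euler} takes the form
\begin{equation}\label{geo}
\left\{\begin{aligned}
&\pa_t[\fm(t,w)]+\ff(t,w)=0,\\
&\pa_th=\fg(w),\\
&\tr\fB(t,h)=0 .
\end{aligned}\right.
\end{equation}
The first equation is tested against solenoidal fields in $H^1_0(\Om)$, and $\tr B$ denotes the part of $B|_S$ normal to $S$. For small $h$, the function $\fg$ is defined as the admissible solution of $N(JF_h^{-1}E\fg)=Nu$. The momentum and the force are
\begin{equation}\label{mf}
\begin{gathered}
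\fm=\rho F^\top\tilde U,\qquad \ff=\rho\big(F^\top(\nabla\tilde U)c-(\nabla\dot\Phi)^\top\tilde U\big)-M^\top\dive\Sigma-N^*(\sigma\tilde H),\\
c=J^{-1}u-F_h^{-1}E\fg,\qquad \dot\Phi=\tilde U-Fc,\qquad \Sigma=\mu J\big(\nabla\tilde UF^{-1}+(\nabla\tilde UF^{-1})^\top\big)F^{-\top}.
\end{gathered}
\end{equation}
Here $\tilde H$ is the mean curvature of $\Phi(\Ga)$ pulled back to $\Ga$, and $\langle N^*\phi,v\rangle=\langle\phi,Nv\rangle$. When $\pa_th=\fg$ we have $\dot\Phi=\pa_t\Phi$.

To define $\fB$, extend the $\nu_i$ and the unit tangent $\mathbf t$ of $S$ so that they are constant on the normal planes of $S$. Let $\pi$ be the orthogonal projection onto $(F\mathbf t)^\perp$, with $\pi=I$ if $d=2$. With a cutoff $\chi$ equal to one near $S$, put
\begin{equation}\label{B}
\fB=\chi\sum_i\sigma_i\frac{\pi F\nu_i}{|\pi F\nu_i|}.
\end{equation}
On $S$ the fractions are the conormals of $\Phi(\Ga_i)$. They are orthogonal to $F\mathbf t$, which is close to $\mathbf t$. Hence $\tr\fB=0$ is equivalent to Neumann's law.

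\subsection{Main theorems}

We measure regularity in spaces $H^s_*$, defined in Section \ref{sec:spaces}. For $d=2$ they are the usual spaces $H^s$. For $d=3$ they carry one further derivative along certain fields tangent to the cluster. Given $0<\delta<1/4$, set
\[
\alpha=\tfrac18,\qquad\beta=\tfrac12(1+\delta),\qquad\kappa=\tfrac12(\tfrac14-\delta).
\]
Let $X$ be the space of pairs $w=(u,h)$ in which $u\in H^{1+\delta}_*(\Om)$ is solenoidal and zero on $\pa\Om$, and $h\in H^{3/2+\delta}_*(\Ga)$ is admissible. We write
\[
\|w\|=\|u\|_{1+\delta,*}+\|h\|_{3/2+\delta,*},\qquad |w|=\|u\|_{0,*}+\|h\|_{1+\delta/2,*},\qquad \|w\|_{[\tau]}=\|w\|+\tau^{-\beta}|w|.
\]
The solution space $\cC_T(X)$ consists of the functions $w:[0,T]\to X$ with finite norm
\begin{equation}\label{CT}
\|w\|_{\cC_T}=\|w(0)\|+\sup_{0\le s<t\le T}\Big(\frac t{t-s}\Big)^\alpha\|w(t)-w(s)\|_{[t-s]} .
\end{equation}
Such functions are bounded in $X$, are H\"older continuous in $X$ for $t>0$, and attain their initial values in the norm $|\cdot|$.

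\begin{theorem}\label{thm:local}
Let $\Ga$ be a smooth cluster obeying Neumann's law. There is $\delta_0\in(0,1/4)$ such that for every $\delta\in(0,\delta_0]$ and every $\bar u$ there are $r_0,r_1,T_0,C>0$ with the following property. Let $0<T\le T_0$, and let $w_0=(u_0,h_0)\in X$ satisfy $\|w_0\|\le r_1$ and $\tr\fB(0,h_0)=0$. Then \eqref{geo} has exactly one solution $w\in\cC_T(X)$ with $w(0)=w_0$ and $\sup_t\|w(t)\|\le r_0$. It obeys
\[
\|w\|_{\cC_T}\le C(\|w_0\|+T^\kappa),
\]
and the map $w_0\mapsto w$ is Lipschitz. Each $\Phi(t)$ is a $C^1$ diffeomorphism of $\bar\Om$, and \eqref{Phi} defines a solution of \eqref{euler}.
\end{theorem}

The choice $w_0=0$ gives a solution starting from the arbitrary pair $(\bar u,\Ga)$. So the theorem imposes no smallness on smooth data, and no condition at the interfaces except Neumann's law.

\begin{theorem}\label{thm:stable}
Let $\Ga$ be a strictly stable equilibrium, let $\bar u=0$, and let $0<\delta\le\delta_0$. Suppose that $w_0\in X$ is sufficiently small, and that $(\id+Eh_0)(\Ga)$ obeys Neumann's law and has the same phase volumes as $\Ga$. Then the solution exists for all $t\ge0$. There is $h_\infty$ such that $(\id+Eh_\infty)(\Ga)$ is the image of $\Ga$ under a rigid motion and
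\[
\|w(t)-(0,h_\infty)\|\le Ce^{-t/C}\|w_0\|,\qquad \|(0,h_\infty)\|\le C\|w_0\|.
\]
\end{theorem}

\begin{theorem}\label{thm:bubble}
For any three tensions satisfying the strict triangle inequalities and any two enclosed volumes there is a standard double bubble in $\R^d$. Every standard double bubble contained in $\Om$ is a strictly stable equilibrium. It is therefore exponentially stable in the sense of Theorem \ref{thm:stable}, for all densities and viscosities.
\end{theorem}

\begin{remark}
Flows with smooth closed interfaces have a well-developed theory \cite{PS}. For the model with triple junctions, Garcke, N\"urnberg and Zhao \cite[Section 1]{GNZ} report that they know of no well-posedness result, in strong or weak form.

The nearest results concern an interface meeting a solid wall. With friction at the contact point, well-posedness near equilibrium in 2-D is proved in \cite{ZT,GT,GTWYZ}, and a priori estimates in 3-D in \cite{GTY}. A fixed angle, which is the analogue of Neumann's law, is treated in \cite{Wi} when the angle is $\pi/2$, and in \cite{GKLMS} for 2-D Stokes flow with a small angle and small data. Triple junctions without a fluid are treated in \cite{DGK} for mean curvature flow, and the stability of double bubbles under surface diffusion in \cite{AAG,GG}.

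On the static side, Lawlor \cite{La} proved that weighted standard double bubbles minimize energy, and Di Matteo \cite{DM} proved nondegeneracy for equal tensions. The appendix gives a direct proof of the statement we need.
\end{remark}

\begin{remark}
Our clusters do not touch $\pa\Om$ and have no points where triple lines meet. Uniqueness is proved for solutions of the form \eqref{Phi}. We do not compare them with weak solutions or with solutions given in other parametrizations.
\end{remark}

The proofs rest on four ideas.

\textbf{Uniform resolvent estimates.} Zheng and Tice \cite{ZT} replace the linearized capillary force $Lh$ by $L(h+\epsilon\pa_th)=L(h+\epsilon Nu)$. This makes the problem for the velocity coercive on the fields whose normal trace lies in $H^1$, and the condition at the corner enters through the weak formulation. The resolvent problem for \eqref{geo} has this form with $\epsilon=1/\lam$, and Neumann's law is its natural boundary condition. We solve it in their space and prove bounds uniform in $\epsilon$. For these we test with a solenoidal extension of the height, following Guo and Tice \cite{GT}. The use of $M$ is also taken from these two papers.

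\textbf{Gain of regularity.} The uniform bounds place $(u,h)$ in $H^1\times H^{3/2}$, which just fails to control the slope of an interface in 2-D. Shneiberg's observation \cite{Sh}, that invertibility is an open property along an interpolation scale, gives $\delta$ more derivatives. No corner exponents have to be computed, which is why the angles and viscosities are arbitrary. In 3-D we add one derivative along the triple line. Derivatives along a contact line play a similar part in \cite{GTY}.

\textbf{Contraction mapping.} The norm \eqref{CT} adapts the weighted H\"older norms used for fully nonlinear parabolic equations \cite{Lu}. In it the nonlinear terms, including the angle condition, lose no derivatives. The flow $\Psi_t$ absorbs the transport of the interfaces by a large velocity.

\textbf{Convergence to equilibrium.} An energy argument gives linear decay modulo $\cR$. A discrete form of the principle of normal stability \cite{PSZ} then gives the nonlinear result.

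\subsection{Notation and terminology}

We use $\|\cdot\|_s$ for the $H^s$ norm on $\Om$, $\Ga$ or $S$, with $H^s(\Ga)=\prod_iH^s(\Ga_i)$. For every real $s$, Sobolev spaces on sets with boundary are spaces of restrictions. We write $(\nabla v)_{kl}=\pa_lv_k$, and $(\cdot,\cdot)$ for the $L^2(\Om)$ product. Constants in $\lesssim$ may depend on $\Om,\Ga,\rho,\mu,\sigma,\bar u,\delta$, but never on $\lam$. Spaces are complexified when $\lam$ is complex.

We use standard trace, interpolation and composition theorems for Sobolev spaces. In particular, multiplication by the indicator of a Lipschitz domain is bounded on $H^s$ for $|s|<1/2$.

\subsection{Plan of the paper}

Section 2 sets up the spaces and the extension operators. Section 3 describes the initial data. Section 4 solves the linear problem. Theorems \ref{thm:local} and \ref{thm:stable} are proved in Sections 5 and 6, and Theorem \ref{thm:bubble} in the appendix.

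\section{Functional setting and basic estimates}

\subsection{Function spaces}\label{sec:spaces}

We first straighten the cluster near a component $S_0$ of $S$. Label the sheets $1,2,3$. Change the signs of the pairs $(n_i,h_i)$ locally so that one rotation by $\pi/2$ of the normal plane takes each $\nu_i$ to $n_i$. Then $\sum\sigma_in_i=0$, and admissibility means $\sum\sigma_ih_i=0$ on $S_0$.

Prolong the sheets smoothly past $S_0$, and let $f_i$ be their signed distance functions. Let $\varsigma$ be the nearest-point projection onto $S_0$; this variable is absent if $d=2$. Then $(f_1,f_2,\varsigma)$ are coordinates near $S_0$. Since $f_3$ vanishes on $S_0$, Taylor's formula gives
\[
\sigma_3f_3=-a_1\sigma_1f_1-a_2\sigma_2f_2,\qquad a_1=a_2=1\text{ on }S_0,
\]
with $a_1,a_2$ smooth. Put $a_3=1$, extend the $a_i$ as positive functions, and set $\gamma_i=a_if_i$. These are defining functions of the sheets, and
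\begin{equation}\label{gamma}
\textstyle\sum_i\sigma_i\gamma_i=0\quad\text{near }S_0 .
\end{equation}
Take coordinates $y_1=\sigma_1\gamma_1$, $y_2=\sigma_2\gamma_2$ and $\varsigma$. The three sheets become products of $S_0$ with rays in the lines $y_1=0$, $y_2=0$ and $y_1+y_2=0$. On $S_0$ the fields $\pa_{y_1},\pa_{y_2}$ are normal to $S_0$. Since the angles are constant, each ray has a linear parameter $r$ with $\pa_r=-\nu_i$ on $S_0$. Let $O$ be a small neighborhood of $S$ of the form $\{|y|<\text{const}\}$.

If $d=2$, let $\mathcal Z=\emptyset$. If $d=3$, fix a finite family $\mathcal Z$ of smooth vector fields on $\bar\Om$ that are tangent to $\pa\Om$ and to every sheet and have no common zero. We choose one of them equal to $\pa_\varsigma$ on $O$ and the others zero on $O$. On $\Om$, $\Ga$ and $S$ define $H^s_*$ by the norm
\[
\|f\|_{s,*}=\|f\|_s+\sum_{Z\in\mathcal Z}\|Zf\|_s .
\]
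The flow $\phi^Z_\tau$ preserves every phase and every sheet. By weak compactness of difference quotients,
\begin{equation}\label{orbit}
\|f\|_{s,*}\simeq\|f\|_s+\sum_Z\sup_{0<|\tau|\le1}|\tau|^{-1}\|f\circ\phi^Z_\tau-f\|_s .
\end{equation}
Consequently derivatives and traces have their usual mapping properties between the starred spaces. So does $N^*:H^{-s}_*(\Ga)\to H_*^{-s-1/2}(\Om)$ for $0<s<1/2$. Multiplication by $\rho$ or $\mu$ is bounded on $H^s_*(\Om)$ for $|s|<1/2$.

\begin{lemma}\label{lem:prod}
Let $(D,s_0)$ be $(\Om,1+\delta)$ or $(\Ga_i,\frac12+\delta)$. Then $H^{s_0}_*(D)\subset C^0(\bar D)$, and for $|s|\le s_0$,
\[
\|af\|_s\lesssim\|a\|_{s_0,*}\|f\|_s,\qquad \|af\|_{s,*}\lesssim\|a\|_{s_0,*}\|f\|_{s,*}.
\]
\end{lemma}

\begin{proof}
Let $d=3$. Localize to a chart in which some $Z\in\mathcal Z$ is the last coordinate derivative, and $D$ is the whole space or a half-space invariant under it. Extend by a higher order reflection, which commutes with this derivative. Write frequencies as $(\xi',\xi'')$, with $\xi''$ dual to the last coordinate. If $d=2$, take $\xi'=\xi$ and omit $\xi''$. In every case $\langle\xi'\rangle^{-s_0}$ and $\langle\xi''\rangle^{-1}$ are square integrable in their own variables. This gives the embedding.

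For $|s|\le s_0$ we have
\[
\langle\xi+\eta\rangle^s\langle\xi\rangle^{-s_0}\langle\eta\rangle^{-s}\lesssim\langle\xi'\rangle^{-s_0}+\langle\eta'\rangle^{-s_0}+\langle\xi'+\eta'\rangle^{-s_0},
\]
because the two largest of $\langle\xi\rangle,\langle\eta\rangle,\langle\xi+\eta\rangle$ are comparable. Pair $af$ with an element of $H^{-s}$. Apply the Cauchy--Schwarz inequality first in $(\xi',\eta')$, and then in $(\xi'',\eta'')$ with the weight $\langle\xi''\rangle^{-1}$ or $\langle\eta''\rangle^{-1}$. The two choices give
\[
\|af\|_s\lesssim\|a\|_{s_0,*}\|f\|_s,\qquad\|af\|_s\lesssim\|a\|_{s_0}\|f\|_{s,*}.
\]
The starred estimate follows from these, \eqref{orbit}, and the identity
\[
(af)\circ\phi_\tau-af=[(a-a\circ\phi_{-\tau})f]\circ\phi_\tau+a(f\circ\phi_\tau-f).\qedhere
\]
\end{proof}

In particular $\mathbb A:=H^{1+\delta}_*(\Om)$ is a Banach algebra, and it contains $H^{2+\delta}(\Om)$.

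Let $A$ be the constant coefficient Stokes operator in $\Om$ with the no-slip condition. Put $V^s=D(A^{s/2})$, and let $V^{-s}$ be its dual. Recall that $V^s\subset H^s$ for $0\le s\le2$, that $V^1$ is the space of solenoidal fields in $H_0^1$, and that $V^{1+\delta}=V^1\cap H^{1+\delta}$. We write
\[
\|v\|_{V^s_\lam}=\|(A+|\lam|)^{s/2}v\|_0,\qquad ((u,v))=\int_\Om\frac\mu2\,\mathbb Du:\mathbb D\bar v .
\]
Korn's inequality gives $((u,u))\gtrsim\|u\|_1^2$ on $V^1$.

\subsection{Extension of the height}

Let $\cH^s=H^s(\Ga)$ for $0\le s<1/2$. For $s>1/2$ let $\cH^s$ be the subspace of admissible functions. Put $\cH^s_*=\cH^s\cap H^s_*(\Ga)$.

\begin{lemma}\label{lem:E}
There is a linear operator $E$, with values supported in a fixed compact subset of $\Om$, that is bounded $\cH^s\to H^{s+1/2}(\Om)^d$ and $\cH^s_*\to H_*^{s+1/2}(\Om)^d$ for $s\in[0,2]\setminus\{\frac12\}$. We have $NEh=h$ if $s>0$, and $Eh=z_h$ on $S$ if $s>1/2$.
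\end{lemma}

\begin{proof}
Take a radial $\varphi\in C_c^\infty(\R^{d-1})$ with integral one, and let
\[
\mathcal Pf(x,y)=\int\varphi(z)f(x-yz)\,dz .
\]
Its symbol is $\hat\varphi(y\xi)$, so it maps $H^s$ to $H^{s+1/2}_{\rm loc}$, with trace $f$ at $y=0$. By a partition of unity we may treat separately functions supported inside one sheet and functions supported close to one $S_0$.

Step 1 -- Away from the junction.

Flatten the sheet to $\{y=0\}$. Multiply $\mathcal Ph$ by an extension of $n_i$ and by a cutoff that vanishes on the other sheets. A tangent field has the form $Z=a(x)\cdot\nabla_x+y\,b(x,y)\cdot\nabla_{x,y}$. Integration by parts in $z$ gives
\[
Z\mathcal Pf-\mathcal P(a\cdot\nabla f)=\int\psi(x,y,z)f(x-yz)\,dz,
\]
with $\psi$ smooth and compactly supported in $z$. Expanding $\psi$ locally in a Fourier series in $(x,y)$ shows that this operator has the same bounds as $\mathcal P$. This proves the starred estimate.

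Step 2 -- Near the junction.

Put $\phi_i=\sigma_ia_ih_i$. For $k=1,2$, extend $\phi_k$ to the plane $y_k=0$ by a reflection bounded on $H^s$ for $0\le s\le2$. Apply $\mathcal P$ with transversal variable $y_k$, and call the result $v_k$. Let
\[
g=\phi_3+(v_1+v_2)|_{\Ga_3}.
\]
On bounded sets $\|g\|_s\lesssim\|h\|_s$. For $s>0$ this is the trace theorem. For $s=0$ it holds because, in a nontangential cone, $\mathcal Pf$ is bounded by the Hardy--Littlewood maximal function of $f$ at the vertex.

If $s>1/2$, then $g=0$ on $S_0$ by admissibility. Parametrize $\Ga_3$ by $(y_2,\varsigma)$. The odd extension of $g$ in $y_2$ therefore lies in $H^s_{\rm loc}$ for all the stated $s$. Apply $\mathcal P$ to it with transversal variable $y_1+y_2$. The result $v_3$ vanishes on $y_2=0$ by oddness. By \eqref{gamma}, the field
\[
v=v_1\pa_{y_1}+(v_2-v_3)\pa_{y_2}
\]
satisfies $v\cdot\nabla(\sigma_i\gamma_i)=\phi_i$ on $\Ga_i$ for $i=1,2,3$. That is, $Nv=h$. It is normal to $S_0$ on $S_0$. Multiply it by a cutoff supported in $O$ and equal to one on the support of $h$. All operations in this step commute with $\pa_\varsigma$, except multiplications by smooth functions. The starred estimate follows.
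\end{proof}

\subsection{The capillary operator}

Let $L$ be the self-adjoint operator on $L^2(\Ga)$ defined by the form
\[
(h,\phi)_{1,\Ga}=\sum_i\sigma_i\int_{\Ga_i}\nabla_\Ga h_i\cdot\nabla_\Ga\bar\phi_i+h_i\bar\phi_i,\qquad h,\phi\in\cH^1 .
\]
Put $K^s=D(L^{s/2})$, with dual $K^{-s}$. On $S$ define $\cB h=\sum_i\sigma_i(\pa_{\nu_i}h_i)n_i$.

\begin{lemma}\label{lem:K}
\begin{enumerate}
\item $K^s=H^s(\Ga)$ for $|s|<\frac12$, and $K^s=\cH^s$ for $\frac12<s\le1$. For $0<s\le1$ the maps $N:H^{s+1/2}\to K^s$ and $E:K^s\to H^{s+1/2}$ are bounded.
\item $K^{3/2+\delta}=\{h\in\cH^{3/2+\delta}:\cB h=0\}$, and $L=\sigma(1-\Delta_\Ga)$ on this space.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $H^1_0(\Ga)\subset K^1\subset H^1(\Ga)$, interpolation with $L^2$ and duality give $K^s=H^s$ for $|s|<1/2$. The maps $N$ and $E$ are thus bounded for $s<1/2$ and for $s=1$, and hence in between. As $NE=I$, we get $K^s=N(H^{s+1/2})$. This is $\cH^s$ when $s>1/2$, by Lemma \ref{lem:E}.

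Translations in $\varsigma$ preserve admissibility. Difference quotients in $\varsigma$, followed by the equation for $\pa_r^2h$, therefore give $K^2\subset H^2(\Ga)$. For $h\in\cH^{3/2+\delta}$ and $\phi\in\cH^1$, Green's formula reads
\[
(h,\phi)_{1,\Ga}=\langle\sigma(1-\Delta_\Ga)h,\phi\rangle+\int_S\cB h\cdot\bar z_\phi .
\]
So $\cB h=0$ on $K^2$, and interpolation and density give one inclusion in (2). Conversely, if $\cB h=0$, the formula gives $Lh\in H^{-1/2+\delta}=K^{-1/2+\delta}$.
\end{proof}

We will use the following property of Bogovski\u\i's operator \cite[Theorem 2.5]{GHH}. On a bounded Lipschitz domain $D$, the divergence has a linear right inverse from mean-zero $L^2(D)$ to $H^1_0(D)$ which is also bounded from the norm of $(H^1(D))^*$ to that of $L^2(D)$.

\begin{lemma}\label{lem:sol}
There is a linear map $E_\sigma:K^{1/2}\to V^1$ with
\[
\|E_\sigma\phi\|_1\lesssim\|\phi\|_{K^{1/2}},\qquad\|E_\sigma\phi\|_0\lesssim\|\phi\|_0,\qquad NE_\sigma\phi=\phi-\iota q(\phi).
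\]
Here $\iota$ is a linear right inverse of $q$ on $\{(c_j):\sum c_j=0\}$, with values in smooth functions that vanish near $S$.
\end{lemma}

\begin{proof}
The adjacency graph of the phases is connected, so one bump function on each sheet suffices to define $\iota$. Let $v=E(\phi-\iota q(\phi))$. Then $\dive v$ has mean zero on each $\Om_j$. Integration by parts bounds its $(H^1(\Om_j))^*$ norm by $C(\|v\|_0+\|Nv\|_0)\lesssim\|\phi\|_0$. In each phase subtract from $v$ the Bogovski\u\i\ field of $\dive v$.
\end{proof}

\section{Initial data}

\subsection{Construction of initial data}

Every smooth cluster close to $\Ga$ has the form \eqref{Phi}.

\begin{lemma}\label{lem:height}
There is a $C^2$ map $\zeta\mapsto h_\zeta$ from a neighborhood of $0$ in $C^8_b(\R^d;\R^d)$ to $\cH_*^{3/2+\delta}$, which vanishes at $0$ and has derivative $N$ there, such that
\[
(\id+Eh_\zeta)(\Ga_i)=(\id-\zeta)^{-1}(\Ga_i)\quad\text{for all }i .
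\]
\end{lemma}

\begin{proof}
Let $\psi=(\id-\zeta)\circ(\id+Eh)$ and $G(\zeta,h)=(a_i^{-1}\,\gamma_i\circ\psi|_{\Ga_i})_i$. This function is admissible by \eqref{gamma}. For $g\in C^8_b$ the gradient of $g\circ(\id+Eh)$ is the product of $(\nabla g)\circ(\id+Eh)\in H^{2+\delta}$ and $F_h\in\mathbb A$. Both factors depend on $(g,h)$ in a $C^2$ way, since $2+\delta>d/2$. Hence $G$ is $C^2$ with values in $\cH_*^{3/2+\delta}$.

We have $G(0,0)=0$ and $DG(0,0)(\zeta,h)=h-N\zeta$, so the implicit function theorem solves $G=0$ for $h$. The resulting $\psi$ is $C^1$-close to the identity. It maps $\Ga_i$ into its prolongation and $S$ into $S$. It therefore maps $\Ga_i$ onto itself.
\end{proof}

A smooth solenoidal velocity $U_0$ that vanishes on $\pa\Om$ is represented by $u_0=M^{-1}(U_0-\bar u)\circ\Phi(0)$. By Lemma \ref{lem:prod}, $u_0$ is small in $\mathbb A$ when $U_0-\bar u$ is small in $C^8$. So the smallness assumption of Theorem \ref{thm:stable} holds for all sufficiently small smooth perturbations.

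\subsection{Compatibility}

The only compatibility condition is Neumann's law, $\tr\fB(0,h_0)=0$. The next lemma corrects a defect in its linearization. For a field $b$ on $S$ normal to $S$, put
\[
\|b\|_{S,\lam}=\|b\|_\delta+|\lam|^\delta\|b\|_0 .
\]

\begin{lemma}\label{lem:lift}
Let $|\lam|\ge1$. There is a linear map $\ell_\lam$ with $\ell_\lam b=0$ on $S$, $\cB\ell_\lam b=b$, and
\[
\|\ell_\lam b\|_{3/2+\delta}+|\lam|\|\ell_\lam b\|_{1/2+\delta}\lesssim\|b\|_{S,\lam}.
\]
Moreover $\|\tr B\|_{S,\lam}\lesssim\|B\|_{1+\delta}+|\lam|^\beta\|B\|_\beta$ for $B\in H^{1+\delta}(\Om)^d$. Both estimates also hold with starred norms.
\end{lemma}

\begin{proof}
On $S_0$ write $b=b_1\sigma_1n_1+b_2\sigma_2n_2$. With a cutoff $\chi$ supported in $O$, set
\[
(\ell_\lam b)_k=-\chi(r)\,r\,e^{-r(|\lam|+|D_\varsigma|)}b_k\quad(k=1,2),\qquad(\ell_\lam b)_3=0 .
\]
On a Fourier mode of frequency $\xi$ in $\varsigma$, the $H^s$ norm is $O((|\lam|+|\xi|)^{s-3/2})$. This gives the first estimate.

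The trace in codimension two maps $H^{1+\delta}$ to $H^\delta$ and $B^1_{2,1}$ to $L^2$. Hence $\|\tr B\|_0\lesssim\|B\|_{1+\delta}^{1-\delta/\beta}\|B\|_\beta^{\delta/\beta}$, and Young's inequality gives the second estimate. For the starred versions, differentiate in $\varsigma$.
\end{proof}

\section{Linear problem}

\subsection{Linearization}

The data $\sd=(m,f,g,B)$ of the linear problem lie in
\[
Y=H^0_*(\Om)^d\times H_*^{-1+\delta}(\Om)^d\times\cH_*^{1/2+\delta}\times\mathbb A^d .
\]
We give $Y$ the product norm and the seminorm $|\sd|=\|m\|_{0,*}+\|B\|_{\beta,*}$. Then $\|\sd\|_{[\tau]}$ and $\cC_T(Y)$ are defined as for $X$. On $\R\times X$ we add $|t|$ to both the norm and the seminorm. Write $\fF=(\fm,\ff,\fg,\fB)$. A prime on any of these maps denotes the derivative in $w$ at $(t,w)=(0,0)$.

\begin{lemma}\label{lem:F}
The map $\fF$ is smooth from a neighborhood of $0$ in $\R\times X$ to $Y$. On this neighborhood, for all $\tau>0$,
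\begin{equation}\label{tame}
\|D\fF[p]\|_{[\tau]}\lesssim\|p\|_{[\tau]},\qquad\|D^2\fF[p,p']\|_{[\tau]}\lesssim\|p\|_{[\tau]}\|p'\| .
\end{equation}
At the origin $\ff\in H_*^{-3/4}$, $\fg=0$ and $\fB=0$. Furthermore,
\begin{equation}\label{lin}
\begin{aligned}
&\fm'w=\rho u+\fm_1h, &&\ff'w=-\dive(\mu\mathbb Du)+N^*\sigma(1-\Delta_\Ga)h+\ff_1w,\\
&\fg'w=Nu, &&\tr\fB'h=\cB h-\textstyle\sum_i\sigma_i(z_h\cdot\pa_{\nu_i}n_i)n_i,
\end{aligned}
\end{equation}
where $\|\fm_1h\|_{0,*}\lesssim\|h\|_{1/2+\delta,*}$ and $\|\ff_1w\|_{-3/4,*}\lesssim\|w\|$.
\end{lemma}

\begin{proof}
Step 1 -- Smoothness.

For a smooth function $G$, the map $(t,h)\mapsto G(t,\id+Eh)$ is smooth into $H^{2+\delta}\subset\mathbb A$. The quantities $F^{\pm1}$, $F_h^{-1}$, $J^{\pm1}$, $\tilde U$ and $\fB$ arise from such compositions, $\nabla Eh$ and $u$ by products and convergent power series. So they are smooth with values in $\mathbb A$.

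The operator $\phi\mapsto N(JF_h^{-1}E\phi)$ on $\cH_*^{1/2+\delta}$ depends smoothly on $h$ and is the identity at $h=0$. Thus $\fg$ is smooth, and $c$ and $\dot\Phi$ are smooth with values in $\mathbb A$. By Lemma \ref{lem:prod}, the first term of $\ff$ and $\Sigma$ are smooth into $H^\delta_*$, and $M^\top\dive\Sigma$ is smooth into $H_*^{-1+\delta}$.

In coordinates on a sheet, $\tilde H=\mathbf n\cdot g^{ab}\pa_a\pa_b\Phi$, where $\mathbf n$ and $g^{ab}$ are the normal and the inverse metric of the image. These two factors lie in $H_*^{1/2+\delta}$. So $\tilde H$ is smooth into $H_*^{-1/2+\delta}(\Ga)$, and $N^*(\sigma\tilde H)$ into $H_*^{-1+\delta}(\Om)$.

Step 2 -- The bounds \eqref{tame}.

Only the seminorms remain to be checked. In a direction $p=(\dot t,\dot u,\dot h)$, the derivative of $F^\top\tilde U$ is a sum of products of $\dot t$, $\dot u$, $E\dot h$ or $\nabla E\dot h$ with coefficients that are smooth maps into $\mathbb A$. The same is true of $\fB$, where $\dot u$ does not occur. We have $\|\dot u\|_{0,*}+\|E\dot h\|_{1+\beta,*}\lesssim|p|$, and $\mathbb A$ multiplies both $H^0_*$ and $H_*^\beta$. This gives the first bound. A second derivative falls on the coefficients, which gives the second.

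Step 3 -- The derivative at the origin.

Put $\xi=Eh$. Then $\fm_1h=\rho((\nabla\xi)^\top\bar u+(\nabla\bar u)\xi)$. At the origin $\Sigma=\mu\mathbb D\bar u\in H_*^{1/4}$. The derivative of $\Sigma$ is $\mu\mathbb Du$ plus $\mu$ times a linear expression in $(\xi,\nabla\xi)$ with smooth coefficients, and the latter term lies in $H_*^{1/4}$. The variation of the mean curvature is
\begin{equation}\label{dH}
\tilde H'h=\Delta_\Ga h+|\nabla_\Ga n|^2h+\xi\cdot\nabla_\Ga H .
\end{equation}
Together with Step 1, these facts give the statements about $\ff$. Finally, the variation of the $i$th conormal in \eqref{B} is $(n_i\cdot\pa_{\nu_i}\xi)n_i$ plus a multiple of $\mathbf t$. On $S$ we have $n_i\cdot\pa_{\nu_i}\xi=\pa_{\nu_i}h_i-z_h\cdot\pa_{\nu_i}n_i$.
\end{proof}

The linear problem is
\begin{equation}\label{linear}
\left\{\begin{aligned}
&\pa_t(\fm'w+m)+\ff'w+f=0\quad\text{in }V^{-1},\\
&\pa_th=Nu+g,\\
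&\tr(\fB'h+B)=0,
\end{aligned}\right.\qquad w(0)=w_0 .
\end{equation}
We solve it by the Laplace transform, beginning with its principal part.

\subsection{Weak solution of the $\epsilon$--problem}

For $\re\lam\ge1$ define $T_\lam(u,h)=(f,g)$ by
\begin{equation}\label{res}
\lam(\rho u,v)+((u,v))+\langle Lh,Nv\rangle=\langle f,v\rangle,\qquad\lam h-Nu=g,
\end{equation}
for solenoidal test fields $v$. For $|\vartheta|\le1/4$ let $\mathcal X_\vartheta=V^{1+\vartheta}\times K^{3/2+\vartheta}$ and $\mathcal Y_\vartheta=V^{-1+\vartheta}\times K^{1/2+\vartheta}$, with the norms
\[
\|u\|_{V_\lam^{1+\vartheta}}+\|h\|_{K^{3/2+\vartheta}}+|\lam|\|h\|_{K^{1/2+\vartheta}}\qquad\text{and}\qquad\|f\|_{V_\lam^{-1+\vartheta}}+\|g\|_{K^{1/2+\vartheta}} .
\]
Then $T_\lam:\mathcal X_\vartheta\to\mathcal Y_\vartheta$ is bounded uniformly in $\lam$ and $\vartheta$. For the first term of \eqref{res}, write $|\lam|=|\lam|^{(1+\vartheta)/2}|\lam|^{(1-\vartheta)/2}$. For the second, use that $\mu$ multiplies $H^\vartheta$. For the terms containing $N$, use Lemma \ref{lem:K}(1).

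\begin{proposition}\label{prop:weak}
The map $T_\lam:\mathcal X_0\to\mathcal Y_0$ is invertible, and its inverse is bounded uniformly for $\re\lam\ge1$.
\end{proposition}

\begin{proof}
Step 1 -- Solving the $\epsilon$--problem.

Let $f\in V^{-1}$ and $g\in K^1$. Put $\epsilon=1/\lam$ and $\eta=g/\lam$. Eliminating $h=\eta+\epsilon Nu$ from \eqref{res} gives
\[
\lam(\rho u,v)+((u,v))+(\eta+\epsilon Nu,Nv)_{1,\Ga}=\langle f,v\rangle .
\]
As in \cite{ZT}, we pose this on $\mathcal W=\{v\in V^1:Nv\in K^1\}$ with the graph norm. Since $\re\lam>0$ and $\re\epsilon>0$, the form is coercive. The Lax--Milgram theorem gives $u\in\mathcal W$, and hence $h\in K^1$.

For $\phi\in K^1$ we have $E_\sigma\phi\in\mathcal W$. Testing with it gives $|(h,\phi)_{1,\Ga}|\le C(\lam,f,g)\|\phi\|_{K^{1/2}}$, so $h\in K^{3/2}$. Since $\mathcal W$ is dense in $V^1$, we obtain $T_\lam(u,h)=(f,g)$. Thus $T_\lam$ has dense range.

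Step 2 -- Estimates independent of $\epsilon$.

Let $(u,h)\in\mathcal X_0$ have norm $\mathsf x$, and let $(f,g)=T_\lam(u,h)$ have norm $\mathsf y\lesssim\mathsf x$. The test field $v=u$ gives
\begin{equation}\label{energy}
\lam(\rho u,u)+((u,u))+\bar\lam\|h\|_{K^1}^2=\langle f,u\rangle+\langle Lh,g\rangle .
\end{equation}
The real part of this identity and the second equation of \eqref{res} yield
\[
\|u\|_1+\|h\|_{K^1}+|\lam|\|h\|_{K^{1/2}}\lesssim(\mathsf{xy})^{1/2}.
\]
Hence $|\lam|\|h\|_{K^1}^2\le|\lam|\|h\|_{K^{1/2}}\|h\|_{K^{3/2}}\lesssim\mathsf x^{3/2}\mathsf y^{1/2}$. Returning to \eqref{energy}, we get the same bound for $|\lam|\|u\|_0^2$. Therefore $\|u\|_{V^1_\lam}\lesssim\mathsf x^{3/4}\mathsf y^{1/4}$.

Now take $v=E_\sigma L^{1/2}h$. By Lemma \ref{lem:sol},
\[
\|v\|_{V^1_\lam}\lesssim\|h\|_{K^{3/2}}+|\lam|^{1/2}\|h\|_{K^1}\lesssim\mathsf x,\qquad\langle Lh,Nv\rangle=\|h\|_{K^{3/2}}^2+O(\|h\|_{K^1}^2).
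\]
So \eqref{res} gives $\|h\|_{K^{3/2}}^2\lesssim(\|u\|_{V^1_\lam}+\mathsf y)\mathsf x$. Altogether $\mathsf x^2\lesssim\mathsf x^{7/4}\mathsf y^{1/4}$, that is, $\mathsf x\lesssim\mathsf y$. With Step 1 this proves the proposition.
\end{proof}

\subsection{Higher regularity}

\begin{proposition}\label{prop:gain}
There is $\delta_0\in(0,1/4)$ such that, for $0<\delta\le\delta_0$, the map $T_\lam:\mathcal X_\delta\to\mathcal Y_\delta$ is invertible, uniformly for $\re\lam\ge1$.
\end{proposition}

\begin{proof}
Let $\Lambda=\operatorname{diag}((A+|\lam|)^{1/2},L^{1/2})$. Its power $\Lambda^z$ is an isometry of $\mathcal X_{\re z}$ onto $\mathcal X_0$, and of $\mathcal Y_{\re z}$ onto $\mathcal Y_0$. So $T(z)=\Lambda^zT_\lam\Lambda^{-z}$ is uniformly bounded in $\mathcal L(\mathcal X_0,\mathcal Y_0)$ for $|\re z|\le1/4$. Its matrix entries in an eigenbasis of $\Lambda$ are entire, so it is holomorphic inside this strip. Cauchy's estimate gives $\|T(\delta)-T(0)\|\le C\delta$ for $\delta\le1/8$, with $C$ independent of $\lam$ and $\delta$. Proposition \ref{prop:weak} and a Neumann series finish the proof.
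\end{proof}

From now on $\delta\le\delta_0$. The Laplace transform of \eqref{linear} involves the operator
\[
\mathbf T_\lam w=(\lam\fm'w+\ff'w,\ \lam h-Nu,\ \tr\fB'h),
\]
whose first component is regarded as a functional on solenoidal fields.

\begin{theorem}\label{thm:res}
There are $\omega\ge1$ and $\theta_0\in(\pi/2,\pi)$ such that
\[
R(\lam)\sd=\mathbf T_\lam^{-1}(-\lam m-f,\ g,\ -\tr B)
\]
defines a holomorphic family in $\mathcal L(Y,X)$ on the sector $|\arg(\lam-\omega)|\le\theta_0$. It satisfies
\begin{equation}\label{resest}
\|R(\lam)\sd\|_{[1/|\lam|]}\lesssim\|\sd\|_{[1/|\lam|]},\qquad\|R(\lam)(0,f,0,0)\|_{[1/|\lam|]}\lesssim|\lam|^{-\kappa}\|f\|_{-3/4,*}.
\end{equation}
\end{theorem}

\begin{proof}
Step 1 -- The inhomogeneous angle condition.

Let $\re\lam\ge1$ and
\[
\mathbf T^0_\lam w=\big(\lam\rho u-\dive(\mu\mathbb Du)+N^*\sigma(1-\Delta_\Ga)h,\ \lam h-Nu,\ \cB h\big).
\]
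Equip $\mathbf X=V^{1+\delta}\times\cH^{3/2+\delta}$, and the space $\mathbf Y$ of triples $(f,g,b)$ with $g$ admissible and $b$ normal to $S$, with the norms
\[
\|u\|_{V_\lam^{1+\delta}}+\|h\|_{3/2+\delta}+|\lam|\|h\|_{1/2+\delta}\qquad\text{and}\qquad\|f\|_{V_\lam^{-1+\delta}}+\|g\|_{1/2+\delta}+\|b\|_{S,\lam}.
\]
The first two components of $\mathbf T_\lam^0$ are uniformly bounded in these norms. Subtracting $\ell_\lam b$ from $h$ therefore reduces the equation $\mathbf T_\lam^0w=(f,g,b)$ to the case $b=0$. By Lemma \ref{lem:K} this case is Proposition \ref{prop:gain}. So $\mathbf T^0_\lam:\mathbf X\to\mathbf Y$ has a uniformly bounded inverse.

Step 2 -- Tangential derivatives.

Let $\phi_\tau$ be the flow of some $Z\in\mathcal Z$. Define a group $G_\tau$ as follows. On velocities,
\[
G_\tau u=\det(\nabla\phi_\tau)(\nabla\phi_\tau)^{-1}u\circ\phi_\tau .
\]
On functionals, $\langle G_\tau f,v\rangle=\langle f,G_{-\tau}v\rangle$. On $h$, $g$ and the components $b_1,b_2$ of $b$, it is composition with $\phi_\tau$. For $|\tau|\le1$ these maps are uniformly bounded on $\mathbf X$ and $\mathbf Y$; for velocities, interpolate between $V^0$ and $V^2$.

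The flow leaves $\rho$, $\mu$ and $\sigma$ invariant, and $G_\tau$ commutes with $\cB$. Changing variables, we see that $G_\tau\mathbf T^0_\lam G_{-\tau}-\mathbf T_\lam^0$ consists of terms of the types
\[
\lam\int_\Om\rho\,a[u,v],\qquad\int_\Om\mu\,a[(u,\nabla u),(v,\nabla v)],\qquad\langle a[h,\nabla_\Ga h,\nabla_\Ga^2h],Nv\rangle,\qquad aNu .
\]
Here $a$ stands for coefficients that are $O(\tau)$ in every $C^k$ norm. The last term is admissible because it equals $Nu-G_\tau NG_{-\tau}u$. The difference thus has norm $O(\tau)$ in $\mathcal L(\mathbf X,\mathbf Y)$, uniformly in $\lam$. If $\mathbf T^0_\lam w=\mathbf y$, Step 1 now gives
\[
\|G_\tau w-w\|_{\mathbf X}\lesssim\|G_\tau\mathbf y-\mathbf y\|_{\mathbf Y}+|\tau|\|\mathbf y\|_{\mathbf Y}.
\]
Define $\mathbf X_*$ and $\mathbf Y_*$ as in \eqref{orbit}, using $G_\tau$. Then $\mathbf T^0_\lam:\mathbf X_*\to\mathbf Y_*$ has a uniformly bounded inverse.

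On functions and distributions, $G_\tau$ differs from composition by a smooth factor $I+O(\tau)$. Hence $\mathbf X_*=X$, with
\[
\|w\|_{\mathbf X_*}\simeq\|w\|+|\lam|^\beta\|u\|_{0,*}+|\lam|\|h\|_{1/2+\delta,*}\gtrsim\|w\|_{[1/|\lam|]} .
\]
The last inequality is interpolation, as $\frac32+\delta-\beta=1+\frac\delta2$. For the same reason,
\begin{equation}\label{dual}
\|(f,0,0)\|_{\mathbf Y_*}\lesssim\min\big\{\|f\|_{-1+\delta,*},\ |\lam|^{-\kappa}\|f\|_{-3/4,*},\ |\lam|^{\beta-1}\|f\|_{0,*}\big\}.
\end{equation}

Step 3 -- Lower order terms and the sector.

By \eqref{lin} and \eqref{dual}, the norm of $\mathbf T_\lam-\mathbf T^0_\lam$ in $\mathcal L(\mathbf X_*,\mathbf Y_*)$ is $O(|\lam|^{\beta-1}+|\lam|^{-\kappa}+|\lam|^{\delta-1})$. So $\mathbf T_\lam$ has a uniformly bounded inverse for $\re\lam\ge\omega$, if $\omega$ is large.

Also $\mathbf T_{\lam'}-\mathbf T_\lam$ has norm $O(|\lam'-\lam|/|\lam|)$. The inverse therefore extends holomorphically, with a uniform bound, to discs about these $\lam$ of radius proportional to $|\lam|$. The discs cover a sector as in the statement. Finally, \eqref{dual} and Lemma \ref{lem:lift} give \eqref{resest}.
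\end{proof}

\subsection{The time-dependent problem}

\begin{theorem}\label{thm:linear}
Let $0<T\le T_1$, $\sd\in\cC_T(Y)$ and $w_0\in X$, with $\tr(\fB'h_0+B(0))=0$. Then \eqref{linear} has a unique solution $w\in\cC_T(X)$, and
\begin{equation}\label{maxreg}
\|w\|_{\cC_T}\le C(T_1)\big(\|w_0\|+\|\sd\|_{\cC_T}\big).
\end{equation}
If $w_0=0$ and $\sd\equiv\fF(0,0)$, then $\|w\|_{\cC_T}\le C(T_1)T^\kappa$. If $\sd=0$, the solution $w(t)=\mathcal S(t)w_0$ is smooth in $t>0$ with values in $X$, and
\begin{equation}\label{smooth}
\|\mathcal S(1)w_0\|\lesssim\|u_0\|_{0,*}+\|h_0\|_{1/2+\delta,*}.
\end{equation}
\end{theorem}

\begin{proof}
We repeatedly use $\|\cdot\|_{[\tau]}\le\max\{1,(\tau'/\tau)^\beta\}\|\cdot\|_{[\tau']}$.

Step 1 -- The solution formula.

Let
\[
k(t)=\frac1{2\pi\mathrm i}\int e^{\lam t}R(\lam)\frac{d\lam}\lam ,
\]
along the boundary of $\{|\arg(\lam-\omega)|\le\theta_0,\ |\lam-\omega|\ge1/t\}$. On this contour $|\lam|\gtrsim1/t$, so \eqref{resest} gives $\|R(\lam)\sd\|_{[t]}\lesssim(t|\lam|)^\beta\|\sd\|_{[t]}$. Hence
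\begin{equation}\label{kernel}
\|k^{(j)}(t)\sd\|_{[t]}\le C_je^{2\omega t}t^{-j}\|\sd\|_{[t]},\qquad j\ge0 .
\end{equation}
The Laplace transform of $k$ is $R(\lam)/\lam$.

Replace $w$ by $w-w_0$ and $\sd$ by $(m-m(0),f+\ff'w_0,g+Nu_0,B-B(0))$. Since $f$ and $g$ do not enter the seminorm, we may reset their values at $t=0$ to zero. So assume $w_0=0$, $\sd(0)=0$ and $\|\sd\|_{\cC_T}\le1$. Extend $\sd$ as a constant beyond $T$, and set
\[
w(t)=k(t)\sd(t)+\int_0^tk'(\tau)\big(\sd(t-\tau)-\sd(t)\big)\,d\tau .
\]
By \eqref{kernel}, for $t\le T$,
\begin{equation}\label{sup}
\|w(t)\|_{[t]}\lesssim1+\int_0^t\tau^{-1}(\tau/t)^\alpha\,d\tau\lesssim1 .
\end{equation}
For larger $t$ the growth is at most exponential. We have $w=\pa_t(k*\sd)$, as one sees by replacing $k$ with $k(\cdot+a)$ and letting $a\downarrow0$. Thus the Laplace transforms satisfy $\hat w=R\hat\sd$, and $w$ solves \eqref{linear}.

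Step 2 -- Increments.

For $s\le t/2$ the bound required in \eqref{CT} follows from \eqref{sup}. Otherwise $\eta=t-s<s$, and
\begin{align*}
w(t)-w(s)={}&\int_0^s[k'(\tau+\eta)-k'(\tau)]\big(\sd(s-\tau)-\sd(s)\big)\,d\tau+\int_0^\eta k'(\tau)\big(\sd(t-\tau)-\sd(t)\big)\,d\tau\\
&+[k(t)-k(s)]\sd(s)+k(\eta)\big(\sd(t)-\sd(s)\big).
\end{align*}
Split the first integral at $\tau=\eta$, and use the bound on $k''$ where $\tau>\eta$. This gives
\[
\|w(t)-w(s)\|_{[\eta]}\lesssim\int_0^\eta\Big(\frac\tau s\Big)^\alpha\frac{d\tau}\tau+\int_\eta^s\Big(\frac\eta\tau\Big)^{1-\beta}\Big(\frac\tau s\Big)^\alpha\frac{d\tau}\tau+\Big(\frac\eta s\Big)^{1-\beta}+\Big(\frac\eta s\Big)^\alpha\lesssim\Big(\frac\eta t\Big)^\alpha,
\]
because $\alpha+\beta<1$. This proves \eqref{maxreg}.

Step 3 -- Uniqueness and the special cases.

Take a solution with zero data on $[0,T]$, and extend it as a constant. It solves \eqref{linear} on $(0,\infty)$ with data $\mathbf 1_{t>T}\,\sd_T$, where $\sd_T=(0,-\ff'w(T),-Nu(T),0)$. Its Laplace transform is $e^{-\lam T}\lam^{-1}R(\lam)\sd_T$, so it vanishes for $t<T$.

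If $w_0=0$ and $\sd\equiv\fF(0,0)$, then $w(t)=k(t)(0,\ff(0,0),0,0)$. The second bound in \eqref{resest} gains a factor $t^\kappa$ in \eqref{kernel}, and hence a factor $T^\kappa$ in the norm.

If $\sd=0$, then $\mathbf T_\lam\hat w=(\fm'w_0,h_0,0)$. So $w(t)=k'(t)(0,-\fm'w_0,h_0,0)$, which gives smoothness and \eqref{smooth}.
\end{proof}

\section{Local well-posedness for the nonlinear system}

This section proves Theorem \ref{thm:local}.

\subsection{Existence of solutions}\label{sec:exist}

Put $\fR(t,w)=\fF(t,w)-\fF(0,0)-\fF'w$.

\begin{lemma}\label{lem:R}
If $r$ and $T$ are small and $\|w^1\|_{\cC_T},\|w^2\|_{\cC_T}\le r$, then
\[
\|\fR(\cdot,w^1)-\fR(\cdot,w^2)\|_{\cC_T}\lesssim(r+T^{1-\beta})\|w^1-w^2\|_{\cC_T},\qquad\|\fR(\cdot,0)\|_{\cC_T}\lesssim T^{1-\beta}.
\]
If $\bar u=0$, then $T$ may be arbitrary and the terms $T^{1-\beta}$ are absent.
\end{lemma}

\begin{proof}
The difference equals $D(t)(w^1-w^2)(t)$, where $D(t)$ is the average of $D_w\fF(t,\cdot)-\fF'$ over the segment from $w^2(t)$ to $w^1(t)$. By \eqref{tame} and the symmetry of $D^2\fF$,
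\[
\|D(t)z\|_{[\tau]}\lesssim(r+t)\|z\|_{[\tau]},\qquad\|(D(t)-D(s))z\|_{[\tau]}\lesssim\max_{j=1,2}\|(t-s,w^j(t)-w^j(s))\|_{[\tau]}\,\|z\| .
\]
The function $t\mapsto t$ has $\cC_T$ norm at most $T+T^{1-\beta}$. Taking $\tau=t-s$ proves the first estimate. The second follows from the first bound in \eqref{tame}. If $\bar u=0$, then $\fF$ does not depend on $t$.
\end{proof}

Consider the complete metric space $\{w\in\cC_T(X):w(0)=w_0,\ \|w\|_{\cC_T}\le r\}$. Send $w$ to the solution $\tilde w$ of \eqref{linear} with $\sd=\fF(0,0)+\fR(\cdot,w)$. The compatibility condition in Theorem \ref{thm:linear} is exactly $\tr\fB(0,h_0)=0$. That theorem and Lemma \ref{lem:R} give
\begin{align*}
\|\tilde w\|_{\cC_T}&\le C(\|w_0\|+T^\kappa)+C(r+T^{1-\beta})\|w\|_{\cC_T},\\
\|\tilde w^1-\tilde w^2\|_{\cC_T}&\le C\|w_0^1-w_0^2\|+C(r+T^{1-\beta})\|w^1-w^2\|_{\cC_T}.
\end{align*}
Choose $r\le r_0$ small, with $r_0$ as in the next subsection, and then choose $r_1$ and $T_0$ small. The map is a contraction of the space into itself, and its fixed point solves \eqref{geo}. The two inequalities also give the bound and the Lipschitz dependence in Theorem \ref{thm:local}.

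\subsection{Uniqueness}

A second solution need not be small in $\cC_T(X)$, so we lower the exponent. Mark with $\flat$ the objects defined with $\delta/2$ in place of $\delta$. Interpolation gives $\|z\|^\flat_{[\tau]}\lesssim\tau^{\delta/4}\|z\|_{[\tau]}$ for $\tau\le1$.

Let $w^1,w^2\in\cC_T(X)$ be solutions bounded by $r_0$ that agree on $[0,t_0]$, where $0\le t_0<T$. For small $T'$,
\[
\|w^j(t_0+\cdot)\|^\flat_{\cC_{T'}}\lesssim r_0+(T')^{\delta/4}\|w^j\|_{\cC_T}.
\]
Apply Theorem \ref{thm:linear} and Lemma \ref{lem:R}, with exponent $\delta/2$, to the difference. Shifting the time adds at most $Ct_0$ to the Lipschitz constant, and nothing if $\bar u=0$. So the $\flat$ norm of the difference is at most $C(r_0+T_0)+o(1)$ times itself as $T'\to0$. For small $r_0$ and $T_0$ the solutions therefore agree beyond $t_0$. Since they are continuous in $|\cdot|$, they agree on $[0,T]$. When $\bar u=0$ this argument needs no restriction on $T$.

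\subsection{Return to Eulerian coordinates}

By Lemma \ref{lem:prod}, $Eh$ is small in $C^1$, so $\Phi(t)$ is a $C^1$ diffeomorphism of $\bar\Om$. Since $w$ is continuous in $X^\flat$, the velocity $U$ is continuous. The equation $\pa_th=\fg$ says that $\tilde U-\pa_t\Phi=Fc$ with $Nc=0$, which is the kinematic condition. The Piola identity gives $\dive(Jc)=-\pa_tJ$. Together with $Nc=0$ this yields
\begin{equation}\label{mass}
\dive(\rho Jc)=-\rho\,\pa_tJ,\qquad\frac d{dt}\int_{\Om_j}J=0 .
\end{equation}

Given $\varphi$ as in \eqref{weak}, put $\tilde\varphi=\varphi\circ\Phi$ and $v=M^{-1}\tilde\varphi$. Then $v\in L^\infty V^1\cap W^{1,\infty}V^0$, so by density it may be used as a test field in \eqref{geo}. We have $Fv=J\tilde\varphi$. By \eqref{mass}, the inertial terms are
\[
\int_0^T-\big(\rho\tilde U,\pa_t(J\tilde\varphi)\big)+\big(\rho J(\nabla\tilde U)c,\tilde\varphi\big)=-\int_0^T\big(\rho J\tilde U,\pa_t\tilde\varphi+(\nabla\tilde\varphi)c\big),
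\]
and $\pa_t\tilde\varphi+(\nabla\tilde\varphi)c=(\pa_t\varphi+U\cdot\nabla\varphi)\circ\Phi$. The viscous term is $(\Sigma,\nabla\tilde\varphi)=\int\mu\mathbb DU:\nabla\varphi$.

The Piola transform preserves fluxes, so the capillary term is $-\sum\sigma_i\langle H_i,\varphi\cdot n_i\rangle_{\Ga_i(t)}$. The divergence theorem on each sheet extends by density to parametrizations in $H^{3/2+\delta}\cap C^1$. Its boundary terms cancel by Neumann's law. The capillary term thus equals $\sum\sigma_i\int_{\Ga_i(t)}\dive_\Ga\varphi$. This proves \eqref{weak} and completes the proof of Theorem \ref{thm:local}.\qed

\section{Stability of equilibria}\label{sec:stab}

Let $\Ga$ be a strictly stable equilibrium and let $\bar u=0$. Now $\ff(0)$ is a gradient, so $\fF(0,0)$ contributes nothing to \eqref{linear}. For every $T$, Section \ref{sec:exist} therefore gives a solution on $[0,T]$ when $w_0$ is small enough. It depends Lipschitz continuously on $w_0$, and $\|w\|_{\cC_T}\le C(T)\|w_0\|$.

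Put $\mathcal J=-\sigma(\Delta_\Ga+|\nabla_\Ga n|^2)$. By \eqref{dH}, \eqref{lin} and Green's formula,
\begin{equation}\label{green}
\fm'w=\rho u,\qquad\ff'w=-\dive(\mu\mathbb Du)+N^*\mathcal Jh,\qquad\cQ(h,\phi)=\langle\mathcal Jh,\phi\rangle+\int_S\tr\fB'h\cdot z_\phi .
\end{equation}
The last expression is the derivative of the first variation $-\int_\Ga(\sigma H-\jump P)\phi+\int_S\sum\sigma_i\nu_i\cdot z_\phi$. This confirms that \eqref{Q} is the second variation, and in particular that it is symmetric.

Neumann's law and the volume constraints are the equation $\mathfrak C(h)=0$, where
\[
\mathfrak C(h)=\Big(\tr\fB(h),\ \Big(\int_{\Om_j}(J-1)\Big)_j\Big),\qquad\mathfrak C'=(\tr\fB',q).
\]
By \eqref{mass} this equation is preserved by the flow. The map $\mathfrak C$ is smooth, with values in pairs consisting of a normal field in $H_*^\delta(S)$ and a vector with sum zero. Its derivative has the bounded right inverse $(b,a)\mapsto\ell_1b+\iota(a-q(\ell_1b))$.

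Choose a linear right inverse of $N$ from $\cR$ to infinitesimal rigid motions, and exponentiate. Apply Lemma \ref{lem:height} to the resulting motions, cut off far from $\Om$. We obtain a $C^2$ map $e$ from a neighborhood of $0$ in $\cR$ to $\cH_*^{3/2+\delta}$, with $e(0)=0$ and $e'(0)=I$, such that $(\id+Ee(\eta))(\Ga)$ is a rigid image of $\Ga$. Each $(0,e(\eta))$ is a stationary solution with $\tilde H=H$ and $\mathfrak C=0$. Differentiating at $0$ gives
\begin{equation}\label{rigid}
\mathcal J\eta=0,\qquad\mathfrak C'\eta=0,\qquad\cQ(\eta,\cdot)=0\qquad\text{for }\eta\in\cR .
\end{equation}
These identities hold at every equilibrium.

\subsection{Energy estimates}

Let $h^\perp$ be the part of $h$ that is $L^2$-orthogonal to $\cR$, and put $w^\perp=(u,h^\perp)$. The form $\cQ$ is a compact perturbation of $(\cdot,\cdot)_{1,\Ga}$. Strict stability and \eqref{rigid} therefore imply $\cQ(h,h)\simeq\|h^\perp\|_1^2$ when $q(h)=0$.

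\begin{lemma}\label{lem:decay}
If $w_0\in X$ and $\mathfrak C'h_0=0$, then $\|(\mathcal S(t)w_0)^\perp\|\le Ce^{-t/C}\|w_0\|$.
\end{lemma}

\begin{proof}
The solution is smooth in $t>0$ and satisfies $\mathfrak C'h=0$. Test with $u$ and with $E_\sigma h^\perp$. By \eqref{green} and Lemma \ref{lem:sol},
\begin{align*}
\frac d{dt}\big[(\rho u,u)+\cQ(h,h)\big]&=-2((u,u)),\\
\frac d{dt}(\rho u,E_\sigma h^\perp)&=-\cQ(h,h)-((u,E_\sigma h^\perp))+(\rho u,E_\sigma(Nu)^\perp)\le-\tfrac12\cQ(h,h)+C\|u\|_1^2 .
\end{align*}
Add a small multiple of the second line to the first. Gronwall's inequality gives $\|u\|_0+\|h^\perp\|_1\le Ce^{-t/C}\|w_0\|$.

By \eqref{rigid}, $\mathcal S(1)$ fixes $\{0\}\times\cR$. The norm on the right of \eqref{smooth} is compactly weaker than that of $X$. So \eqref{smooth} and Ehrling's lemma give
\[
\|w^\perp(t+1)\|\le C\|\mathcal S(1)w^\perp(t)\|\le\tfrac12\|w^\perp(t)\|+C\big(\|u(t)\|_0+\|h^\perp(t)\|_0\big).
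\]
Iterating this, with \eqref{maxreg} on $[0,1]$, proves the lemma.
\end{proof}

\subsection{Global existence and decay}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Fix $T$ so large that $Ce^{-T/C}\le1/8$ in Lemma \ref{lem:decay}. Constants below may depend on $T$.

Step 1 -- One time step.

Let $w_n=(u_n,h_n)$ satisfy $\mathfrak C(h_n)=0$, let $\eta_n\in\cR$, and suppose that both have norm at most a small number $r$. Put $\bar w_n=(0,e(\eta_n))$ and $y_n=w_n-\bar w_n$. Since $\mathfrak C$ vanishes at both heights, $\mathfrak C'(h_n-e(\eta_n))=O(r\|y_n\|)$. Using the right inverse, write $y_n=y'+y''$, where the height of $y'$ lies in $\ker\mathfrak C'$ and $\|y''\|\le Cr\|y_n\|$.

Let $w$ be the solution on $[0,2T]$ with $w(0)=w_n$. Lipschitz dependence gives
\begin{equation}\label{step}
\|w-\bar w_n\|_{\cC_{2T}}\le C\|y_n\|.
\end{equation}
The function $w-\bar w_n-\mathcal S(\cdot)y'$ solves \eqref{linear} with initial value $y''$ and data $\fR(w)-\fR(\bar w_n)$. By Theorem \ref{thm:linear} and Lemma \ref{lem:R}, its norm is at most $Cr\|y_n\|$.

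Write $\mathcal S(T)y'=(0,\eta')+(\mathcal S(T)y')^\perp$, where $\eta'\in\cR$ and $\|\eta'\|\le C\|y_n\|$. Set $w_{n+1}=w(T)$ and $\eta_{n+1}=\eta_n+\eta'$. Since $e(\eta_{n+1})-e(\eta_n)=\eta'+O(r\|y_n\|)$, for small $r$ we obtain
\[
\|y_{n+1}\|\le(\tfrac18+Cr)\|y_n\|\le\tfrac12\|y_n\|,\qquad\|\eta_{n+1}-\eta_n\|\le C\|y_n\| .
\]

Step 2 -- Iteration.

Start from the given $w_0$ and $\eta_0=0$. By induction $\|y_n\|\le2^{-n}\|w_0\|$ and $\|w_n\|+\|\eta_n\|\le C\|w_0\|\le r$, if $w_0$ is small. The solutions on the overlapping intervals $[nT,(n+2)T]$ agree by uniqueness, so they define a global solution. The $\eta_n$ converge geometrically to some $\eta_\infty$. With $h_\infty=e(\eta_\infty)$, the estimate \eqref{step} gives the theorem.
\end{proof}

\appendix

\section{Properties of standard double bubbles}

Here we prove Theorem \ref{thm:bubble}. Place the junction at $S=\{|x|=R,\ x_d=0\}$. Let the caps meet the plane $x_d=0$ at the signed angles $-\pi<\theta_1<\theta_2<\theta_3<\pi$. Neumann's law reads $\sum\sigma_ie^{\mathrm i\theta_i}=0$. It holds for some positive tensions, unique up to a common factor, exactly when
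\begin{equation}\label{angles}
\theta_2-\theta_1<\pi,\qquad\theta_3-\theta_2<\pi,\qquad\theta_3-\theta_1>\pi .
\end{equation}
With normals pointing in the direction of increasing $\theta$, we have $H_i=-(d-1)R^{-1}\sin\theta_i$. So $\sum\sigma_iH_i=0$, and the cluster is an equilibrium.

Step 1 -- The volume function.

The signed volume under a cap is $v=R^df(\theta)$, where $f$ is odd and
\[
f'(\theta)=\frac{\pi}{4\cos^4(\theta/2)}\quad(d=3),\qquad f'(\theta)=\frac{2(\sin\theta-\theta\cos\theta)}{\sin^3\theta}\quad(d=2).
\]
In both cases $\log f'$ is even and strictly convex on $(-\pi,\pi)$. For $d=3$ this is clear. For $d=2$ let $j_k>k\pi$ be the positive roots of $\tan x=x$. The product expansions of the numerator and the denominator give
\[
\log f'(\theta)=\log\tfrac23+\sum_{m\ge1}\frac{\theta^{2m}}m\sum_{k\ge1}\big(3(k\pi)^{-2m}-j_k^{-2m}\big),
\]
and every coefficient of $\theta^{2m}$ is positive.

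The tensions fix the differences $\theta_{i+1}-\theta_i$. Shift the three angles together. Since $f(\theta)\to\pm\infty$ as $\theta\to\pm\pi$, the ratio of the enclosed volumes $v_3-v_2$ and $v_2-v_1$ takes every positive value. Scaling then gives any two volumes.

Step 2 -- Variations through caps.

Let $\mathscr A(R,s)$ be the weighted area of the three caps with base radius $R$ and volumes $v_i+s$. This family preserves the enclosed volumes. The first variation formula gives
\[
\pa_R\mathscr A=|S|\sum\sigma_i\cos\theta_i,\qquad\pa_s\mathscr A=\frac{d-1}R\sum\sigma_i\sin\theta_i .
\]
We claim that the Hessian at the equilibrium is positive definite.

Along a null vector we have $\sum\sigma_ie^{\mathrm i\theta_i}\dot\theta_i=0$, so all $\dot\theta_i$ equal one number $\dot\theta$. Conservation of $v_{i+1}-v_i$ gives
\[
d\,\frac{\dot R}R+\dot\theta\,\frac{f'(\theta_{i+1})-f'(\theta_i)}{f(\theta_{i+1})-f(\theta_i)}=0,\qquad i=1,2 .
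\]
The two quotients are weighted averages of the strictly increasing function $(\log f')'$ over adjacent intervals, so they differ. Hence $\dot\theta=\dot R=0$, and then $\dot s=0$.

The Hessian is thus nondegenerate on the convex set of angles satisfying \eqref{angles}, and its signature is constant there. Take $\theta=(-2\pi/3,0,2\pi/3)$ and $R=\sigma_i=1$. Then $\pa_R\pa_s\mathscr A=0$ by symmetry, while
\[
\pa_R^2\mathscr A=d|S|\sum_i\frac{f(\theta_i)\sin\theta_i}{f'(\theta_i)}>0,\qquad\pa_s^2\mathscr A=(d-1)\Big(\frac1{f'(0)}-\frac1{f'(2\pi/3)}\Big)>0 .
\]
This proves the claim.

Step 3 -- Variations that fix the junction.

Suppose that $\tilde h\ne0$ vanishes on $S$ and has mean zero on each cap. Then $\cQ(\tilde h,\tilde h)>0$. On a flat cap this is immediate. On a curved cap extend $\tilde h_i$ by zero to the whole sphere, where $|\nabla_\Ga n_i|^2$ is the first nonzero eigenvalue of $-\Delta$. Equality in Poincar\'e's inequality would make the extension a linear function that vanishes on an open subset of the sphere, and hence zero.

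Step 4 -- General variations.

Let $h\in\cH^1$ and $q(h)=0$. If $d=3$, expand $h$ in the modes $\cos m\varphi$ and $\sin m\varphi$ of the azimuth. If $d=2$, split it into its even part ($m=0$) and its odd part ($m=1$) in $x_1$. The form $\cQ$ splits accordingly, and each part has zero flux. So we may treat one mode at a time.

Let $m=0$. Vary the radius and the height of $S$ and the three angles. We can do this so that the normal velocity $h^0$ has the same values on $S$ as $h$ and the same integral over each cap. Then $\tilde h=h-h^0$ is as in Step 3, or zero. The function $\mathcal Jh^0$ is constant on each cap, so $\cQ(h^0,\tilde h)=0$ by \eqref{green}. Since $q(h^0)=0$, the variation $h^0$ is a vertical translation plus a variation from Step 2. By \eqref{rigid} and Steps 2 and 3, $\cQ(h,h)>0$ unless $h\in\cR$.

Let $m=1$; by symmetry we take the cosine mode. The normal components of the rigid fields $e_1$ and $x_1e_d-x_de_1$ are multiples of $x_1$ on each cap. The first field displaces $S$ horizontally and the second vertically. So some combination $h^0\in\cR$ agrees with $h$ on $S$. By \eqref{rigid} and Step 3, $\cQ(h,h)=\cQ(h-h^0,h-h^0)>0$ unless $h=h^0$.

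Let $m\ge2$ and $h=g\cos m\varphi\ne0$; the sine mode is the same. Then $h^1=g\cos\varphi$ lies in $\cH^1$. Only the azimuthal derivative distinguishes the two values of the form, so $\cQ(h,h)>\cQ(h^1,h^1)\ge0$.

The double bubble is therefore strictly stable, and Theorem \ref{thm:stable} applies.\qed

\end{document}
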